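# Vortices for every vacuum of the non-Abelian Chern–Simons–Higgs system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The self-dual Chern–Simons–Higgs system of a simple Lie algebra of rank $N$ has $2^N$ vacua. We prove that each vacuum supports a solution with arbitrarily prescribed vortex points. In the plane this gives non-topological solutions, and mixed solutions of every type, with decay exponents prescribed almost everywhere in an unbounded open set. On a torus, or any closed surface, it gives $2^N$ solutions for large coupling. We also prove the Palais–Smale condition in every rank.

## 1. Introduction

Let $K$ be the Cartan matrix of a simple Lie algebra of rank $N$. We study the system [D]
$$\Delta u_i=\lambda\sum_jK_{ji}e^{u_j}\Big(\sum_kK_{kj}e^{u_k}-1\Big)+4\pi\mu_i,\qquad i=1,\dots,N. \tag{1}$$
Here $\lambda>0$, and $\mu_i$ is a sum of $n_i\ge0$ Dirac masses at the vortex points. We assume $n=(n_i)\neq0$.

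Each $J\subset\{1,\dots,N\}$, with complement $I$, determines a *vacuum*: $e^{u_j}=0$ for $j\in I$, and $\sum_kK_{kj}e^{u_k}=1$ for $j\in J$. For $\beta\in(1,\infty)^I$, a solution on $\mathbb R^2$ has *type* $(J,\beta)$ if, as $|x|\to\infty$,

- $u_j$ tends to its vacuum value for $j\in J$;
- $u_j+2\beta_j\log|x|$ has a finite limit for $j\in I$.

The solution is called topological if $I=\emptyset$, non-topological if $J=\emptyset$, and mixed otherwise.

### Previous results

*The plane.* Yang [Y] constructed topological solutions in every rank. For $N=1$, non-topological solutions with arbitrary vortex points were found by Chae–Imanuvilov [CI]. Choe–Kim–Lin [CKL1] obtained them for all but finitely many $\beta>n+2$.

For systems, the existence of non-topological and mixed solutions is a long-standing problem; see [KLL, CKLL]. The best results I know concern rank two.

- Ao–Lin–Wei [ALW1, ALW2] found non-topological solutions by perturbing the Toda system, under conditions on the vortex numbers or positions.
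- For $SU(3)$ with all vortices at one point, Choe–Kim–Lin [CKL2] found radial non-topological solutions whenever
$$\begin{gathered}2\beta_1+\beta_2>n_1+2n_2+6,\qquad \beta_1+2\beta_2>2n_1+n_2+6,\\ -2n_1-n_2-3<\beta_2-\beta_1<n_1+2n_2+3.\end{gathered}\tag{2}$$
- Kuo–Lee–Lin [KLL] began a program to treat prescribed $\beta$ and general vortex points by degree theory. They constructed solutions near one side of (2), under a nondegeneracy hypothesis.
- Mixed solutions are known in the radial case, and for more general vortex points under a nondegeneracy hypothesis; see [CKLL].

*The torus.* For $SU(3)$, Nolasco–Tarantello [NT] found solutions for each vacuum at the lowest energy level, and two solutions in general. Further $SU(3)$ solutions appear in [LY, FLL]. In higher rank one solution is known [HY, HLY]. Han–Tarantello [HT] obtained two for $SU(N+1)$ with $3\le N\le5$, and left the Palais–Smale condition open for $N\ge6$.

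### New results

Let $j\mapsto j^*$ be the involution of the Dynkin diagram induced by $-w_0$, where $w_0$ is the longest element of the Weyl group. For $SU(N+1)$ it is $j^*=N+1-j$.

**Theorem 1.** *Let $I\neq\emptyset$. There are an unbounded open set $\mathcal O\subset(1,\infty)^I$ and a Lebesgue null set $\Sigma$, depending only on $K,n,J$, with the following property. For every $\beta\in\mathcal O\setminus\Sigma$, every $\lambda>0$ and every position of the vortex points, (1) has a solution of type $(J,\beta)$ on $\mathbb R^2$. Moreover:*

*(a) If $J=\emptyset$ and $\beta^*_j=n_{j^*}+2$, then $\mathcal O$ contains the nonempty polyhedron*
$$0<\big((K^T)^{-1}(\beta-\beta^*)\big)_j<\beta_j-1,\qquad j=1,\dots,N. \tag{3}$$

*(b) If $|I|=1$, then $\mathcal O=(\nu+2,\infty)$ with $\nu$ given by (9), and $\Sigma$ is countable.*

For $SU(3)$, (3) is exactly (2). So for almost every $\beta$, the theorem of [CKL2] extends to arbitrary vortex points and to every simple Lie algebra. We do not determine all attainable exponents.

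**Theorem 2.** *Let $M$ be a closed connected Riemannian surface and $\delta>0$. There is $\lambda_1=\lambda_1(M,K,n,\delta)$ such that, for $\lambda>\lambda_1$, any vortex points and every $J$, (1) has a solution whose exponential $(e^{u_j})_j$ is within $L^2$-distance $\delta$ of the vacuum $J$. In particular, there are at least $2^N$ solutions for large $\lambda$.*

**Theorem 3.** *On $M$, the action functional of (1) satisfies the Palais–Smale condition for every $N$ and every $\lambda>0$.*

For Theorem 1 we follow [CKL1] in collapsing the vortex points and using degree theory. The new ingredient is a compactness theorem that needs no classification of bubbles. On a logarithmic scale, a divergent sequence of solutions converges to a piecewise linear map on a finite tree. An orthogonality relation and Sard's theorem show that such trees occur only for a null set of exponents. We then show that the degree is nonzero by a wall-crossing induction on the number of decaying components.

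## 2. Normalization and the energy identity

Inequalities between vectors are componentwise, and $\mathbf 1=(1,\dots,1)$. A *Stieltjes matrix* is symmetric and positive definite, with nonpositive off-diagonal entries. Its inverse has nonnegative entries, all positive if the matrix is irreducible.

Write $K^T=S\Lambda$, where $S$ is the Gram matrix of a system of simple roots and $\Lambda=\operatorname{diag}(2/S_{jj})$. Then $S$ is an irreducible Stieltjes matrix. After adding $\log\Lambda_{jj}$ to $u_j$, (1) becomes
$$\Delta u=\lambda Sf+4\pi\mu,\qquad U_j=e^{u_j},\quad f_j=U_j\big((SU)_j-1\big). \tag{4}$$
We also use (4) for general Stieltjes matrices, and for sources $\mu\ge0$ consisting of finitely many atoms and a smooth density. Put
$$W(U)=\tfrac12U\cdot SU-\mathbf 1\cdot U,\qquad V(U)=\sum_jU_j\big((SU)_j-1\big)^2 .$$
Then $f_j=\partial W/\partial u_j$, and Cauchy–Schwarz gives $V\ge c|U|^3-C$. The zeros of $V$ are the vacua $r^J$, equal to $S_{JJ}^{-1}\mathbf 1$ on $J$ and to $0$ on $I$. For $j\in I$ we set $\kappa_j=1-(Sr^J)_j\ge1$.

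Let $r=S^{-1}\mathbf 1$. A direct computation gives the Bogomol'nyi energy identity
$$\Delta(\mathbf 1\cdot U-r\cdot u)=4|\nabla\sqrt U|^2+\lambda V(U)+4\pi(U-r)\cdot\mu . \tag{5}$$
It holds in distributions, because $U_j$ vanishes like a positive power of the distance at each atom of $\mu_j$.

## 3. Closed surfaces

Let $\Delta u^0=4\pi(\mu-n/|M|)$ with $\int u^0=0$. A bar denotes the mean value.

### Proof of Theorem 2

For $0\le\theta\le\sigma\le1$, $\sigma>0$ and $\lambda\ge1$, consider
$$\Delta v=\lambda Sf(U)+4\pi\sigma n/|M|,\qquad U=e^{\theta u^0+v}. \tag{6}$$
This is (4) with the nonnegative source $\theta\mu+(\sigma-\theta)n/|M|$. By (5),
$$\int_M 4|\nabla\sqrt U|^2+\lambda V(U)\le4\pi\sigma\, r\cdot n. \tag{7}$$
So $\sqrt U$ is bounded in $H^1$, and $U$ is precompact in every $L^p$, $p<\infty$.

If $\lambda\to\infty$ or $\sigma\to0$, any limit of $\sqrt U$ is an $H^1$ function with finitely many values. It is therefore constant, and its square is a vacuum. We may assume $\delta$ is small. Hence for $\lambda>\lambda_1$, every solution of (6) satisfies $\|U-r^J\|_2<\delta/2$ for exactly one $J$. Fix such a $\lambda$.

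Elliptic estimates bound $v-\bar v$ uniformly, and Jensen's inequality bounds $\bar v$ from above. Also
$$\lambda\int f_j=-4\pi\sigma(S^{-1}n)_j<0,\qquad |f_j|\le Ce^{\bar v_j}. \tag{8}$$
Thus $v$ is bounded as long as $\sigma$ stays away from $0$.

Write (6) as the fixed point equation $v=(1-\Delta)^{-1}(v-\lambda Sf-4\pi\sigma n/|M|)$ in $C(M)^N$. The Leray–Schauder degree of the solutions with $\|U-r^J\|_2<\delta$ is then defined and independent of $(\theta,\sigma)$. We compute it for $\theta=0$ and small $\sigma$.

As $\sigma\to0$ we have $f\to0$ in $L^2$. So $v-\bar v\to0$ and $U\to r^J$ uniformly. Put $w_J=v_J$ and $w_j=v_j-\log\sigma$ for $j\in I$. By (8), $w$ converges in $H^2$ to the constant $w^*$ given by
$$e^{w_j^*}=r^J_j\quad(j\in J),\qquad e^{w_j^*}=\frac{4\pi(S^{-1}n)_j}{\lambda\kappa_j|M|}\quad(j\in I).$$
Multiply (6) by $S^{-1}$, and for $j\in I$ divide the mean-value part of the $j$-th equation by $\sigma$. The resulting equation for $w$ extends smoothly to $\sigma=0$. Its linearization $H^2\to L^2$ at $(w^*,0)$ is Fredholm of index zero.

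With $\mathsf R=\operatorname{diag}(r^J_j)_{j\in J}$, an element $\phi$ of the kernel satisfies
$$(S^{-1}\Delta\phi)_J=\lambda\mathsf RS_{JJ}\mathsf R\phi_J,\qquad (S^{-1}\Delta\phi)_I=0 .$$
Testing with $\phi$ gives $\nabla\phi=0$ and $\phi_J=0$. The mean-value equations then give $\kappa_j\phi_j=0$ for $j\in I$.

By the implicit function theorem, for small $\sigma$ there is exactly one solution in our set, and it is nondegenerate. The degree is $\pm1$, so a solution exists at $\theta=\sigma=1$. ∎

### Proof of Theorem 3

With $u=u^0+v$, the functional is, up to a constant,
$$\mathcal I(v)=\int_M\tfrac12\nabla v\cdot S^{-1}\nabla v+\lambda W(U)+\tfrac{4\pi}{|M|}S^{-1}n\cdot v .$$
Consider a sequence with $\mathcal I'(v)\to0$. By density we may assume that each $v$ is smooth.

Let $\Phi(u)=h(\log\sum_je^{u_j})$. Here $h$ is smooth and convex, with $h'=0$ on $(-\infty,A]$ and $h'=1$ on $[A+1,\infty)$. Put
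$$\gamma=h'\big(\log(\mathbf 1\cdot U)\big),\qquad \zeta=\nabla\Phi(u)=\frac{\gamma\,U}{\mathbf 1\cdot U}.$$
The function $\zeta_j$ is Lipschitz and vanishes on the support of $\mu_j$. Therefore
$$\mathcal I'(v)[S\zeta]=\int\nabla u\cdot\nabla\zeta+\lambda f\cdot S\zeta .$$
The Hessian of $\Phi$ is bounded and nonnegative, so $\nabla u\cdot\nabla\zeta\ge c|\nabla\zeta|^2$. By Jensen's inequality, $f\cdot S\zeta\ge\gamma(X^2-X)$, where $X=U\cdot SU/(\mathbf 1\cdot U)\ge c|U|$. For a large fixed $A$ we obtain
$$\|\zeta\|_{H^1}^2+\int\gamma|U|^2\le o(1)\|\zeta\|_{H^1}.$$
Hence $f$ is the sum of a uniformly bounded term and a term tending to $0$ in $L^1$.

It follows that $v-\bar v=v^{(1)}+v^{(2)}+v^{(3)}$, with mean-zero terms satisfying $\|v^{(1)}\|_\infty\le C$, $\|\Delta v^{(2)}\|_1\to0$ and $\|\nabla v^{(3)}\|_2\to0$. By the Brezis–Merle [BM] and Moser–Trudinger inequalities, $e^{|v-\bar v|}$ is eventually bounded in each $L^p$.

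Jensen's inequality bounds $\bar v$ from above. The relation $\lambda\int f_j\to-4\pi(S^{-1}n)_j<0$ bounds it from below. So $f$ is bounded in $L^2$, and the sequence is precompact in $H^1$. ∎

## 4. Billiard paths and balanced trees

From now on we work in $\mathbb R^2$ and scale so that $\lambda=1$. Fix $J$, let $d=|I|\ge1$, and put
$$Q=-S_{IJ}S_{JJ}^{-1}\ge0,\qquad G=S_{II}+QS_{JI},\qquad \nu=n_I+Qn_J\ge0. \tag{9}$$
Then $G$ is a Stieltjes matrix and $G^{-1}\nu=(S^{-1}n)_I$. Under the hypotheses of Theorem 1, $G^{-1}\nu>0$.

On $\mathbb R^d$ define
$$\langle x,y\rangle=x\cdot G^{-1}y,\qquad \|x\|^2=\langle x,x\rangle,\qquad P(q)=\|q\|^2-2\langle\mathbf 1,q\rangle .$$

A *billiard path* is a Lipschitz map $\psi$ from a closed interval to $(-\infty,0]^d$ with two properties. First, $\|\psi'\|$ is constant almost everywhere. Second, $\psi''=-G\mathfrak m$ in the interior of the interval, where each $\mathfrak m_j$ is a nonnegative measure carried by $\{\psi_j=0\}$.

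**Lemma 4.** *For a billiard path, $\|\psi\|^2$ is a polynomial of degree at most two. On each compact interval, $\psi$ consists of finitely many affine pieces.*

*Proof.* We have $(\|\psi\|^2)''=2\|\psi'\|^2-2\psi\cdot\mathfrak m=2\|\psi'\|^2$.

Fix $t_0$, possibly an endpoint. Let $\tilde\psi$ be the orthogonal projection of $\psi$ onto $\operatorname{span}\{Ge_j:\psi_j(t_0)=0\}$. Since $\langle\psi,Ge_j\rangle=\psi_j$, we have $\tilde\psi(t_0)=0$. Near $t_0$ the difference $\psi-\tilde\psi$ is affine, so $\|\tilde\psi'\|$ equals a constant $c$.

The same computation gives $\|\tilde\psi(t)\|=c|t-t_0|$. This is equality in the triangle inequality, so $\tilde\psi$ is affine on each side of $t_0$. ∎

When a billiard path reaches the interior of a facet from the open orthant, it undergoes the usual reflection. So it is determined forwards and backwards by its position and velocity until it meets a face of codimension at least two.

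Consider a finite rooted tree with root $*$ and a marked leaf $o\ne *$. Write $v^+$ for the parent of $v$, and $w\preceq v$ if $w$ is $v$ or a descendant of $v$. Give the vertices heights $t_v$, equal to $0$ at the leaves, with $\ell_v=t_{v^+}-t_v>0$. Attach vectors $m_v\ge0$ and $\psi_v\le0$ with $m_v\cdot\psi_v=0$, and put
$$q_v=G\sum_{w\preceq v}m_w-\nu\,1_{\{o\preceq v\}} .$$
We call this a *balanced tree* if
$$\psi_{v^+}-\psi_v=\ell_v(\mathbf 1-q_v)\quad(v\ne *),\qquad P(q_v)=\sum_{w^+=v}P(q_w)\quad(v\text{ not a leaf}).$$
Its *exponent* is $\beta=q_*$, and its *offset* is $a=\psi_*-t_*(\mathbf 1-\beta)$. It is *trivial* if $\psi_o=0$ and $m_v=0$ for all $v\ne o$.

**Lemma 5.** *(i) If $G^{-1}\nu>0$, a balanced tree with $a=0$ is trivial.*

*(ii) Let $\mathcal H\subset\mathbb R^d$ be an affine subspace. For almost every $\beta\in\mathcal H$, the offset of every balanced tree with exponent $\beta$ is orthogonal to the directions of $\mathcal H$.*

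*Proof.* For vectors $g_v$ with partial sums $\hat g_v=\sum_{w\preceq v}g_w$, summation by parts gives
$$\sum_v\langle\psi_v,g_v\rangle=\langle\psi_*,\hat g_*\rangle+\sum_{v\ne*}\ell_v\langle q_v-\mathbf 1,\hat g_v\rangle. \tag{10}$$
If $h_v=\sum_{w^+=v}h_w$ at every vertex that is not a leaf, then
$$\sum_{v\ne*}\ell_vh_v=t_*h_*. \tag{11}$$

(i) Take $\hat g_v=q_v$ and $h_v=P(q_v)$. Since $\sum\ell_vq_v=t_*\beta-G\sum t_vm_v$, we obtain
$$\langle a,\beta\rangle+\langle\psi_o,\nu\rangle=\sum_vt_v\,\mathbf 1\cdot m_v\ge0 .$$
If $a=0$, this forces $\psi_o=0$. Following the path from $o$ to the root gives $a=\psi_o+G\sum_vt_{v\vee o}m_v$, where $v\vee o$ is the lowest common ancestor. Hence $m_v=0$ for $v\neq o$.

(ii) Differentiate along a smooth curve of balanced trees of one combinatorial type. If a component of $\psi_v$ is nonzero, the same component of $m_v$ vanishes nearby. So $\psi_v\cdot\dot m_v=0$.

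Take $g_v=G\dot m_v$ in (10). In (11) take $h_v=\langle q_v-\mathbf 1,\dot q_v\rangle$, which is half the derivative of $P(q_v)$. The result is
$$\langle a,\dot\beta\rangle=0. \tag{12}$$
There are countably many combinatorial types. The trees of one type with $\beta\in\mathcal H$ form a semialgebraic set, hence a finite union of connected smooth manifolds. By Sard's theorem, almost every point of $\mathcal H$ is a regular value of $\beta$ on all these manifolds. At such a value, (12) gives the claim. ∎

Define $\Sigma$ to be the set of exponents of balanced trees with $a\neq0$. It is null by Lemma 5(ii). If $d=1$, it is countable by (12).

## 5. Compactness in the plane

Consider a compact family of data $(S,\mu)$, all with the same $G$ and $\nu$. Here $S$ is a Stieltjes matrix, and $\mu$ consists of a bounded number of atoms with nonnegative real weights.

Fix a radial function $\chi\le0$ that is smooth off $0$, supported in the unit disc, and equal to $2\log|x|$ near $0$. Put $u^0=\chi*\mu$. Then $\Delta u^0=4\pi\mu-g$ with $g\in C_c^\infty$. Let $\omega=\log(1+|x|^2)$ and $\Gamma=\frac1{2\pi}\log|x|$.

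For a solution of type $(J,\beta)$, put
$$\eta=u_J-\log r^J_J,\quad y=u_I+Q\eta,\quad \zeta=\eta-u_J^0,\quad z=y-u^0_I-Qu_J^0+\beta\omega. \tag{13}$$
The combination $y$ appears in rank two in [CKLL]. By (4) and Liouville's theorem,
$$\Delta y=Gf_I+4\pi(\mu_I+Q\mu_J),\quad y=\text{const}+\Gamma*\Delta y,\quad \int f_I=-4\pi G^{-1}(\beta+\nu). \tag{14}$$

**Proposition 6.** *Let $u^k$ be solutions of type $(J,\beta^k)$ for data in the family, with $\beta^k\to\beta\in(1,\infty)^I$. Along a subsequence, one of the following holds.*

*(A) $(1+|x|)^2|\zeta^k|+|z^k|\le C$.*

*(B) There is a nontrivial balanced tree with exponent $\beta$.*

*Proof.* We pass to subsequences freely and usually omit $k$. Constants are independent of $k$. Choose $R_0>3$ so that all sources lie in $B_{R_0-3}$.

**Step 1: uniform bounds.** The function $\mathbf 1\cdot U-r\cdot u$ is subharmonic near infinity, where it equals $2r_I\cdot\beta^k\log|x|+O(1)$. So (5) gives
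$$\int4|\nabla\sqrt U|^2+V(U)=4\pi(r\cdot n+r_I\cdot\beta^k)\le C. \tag{15}$$
Thus $U$ is bounded in $L^4$, and $f$ in $L^2$, on every unit disc. On such a disc, $u_j$ is a subharmonic function plus a bounded function. The mean value inequality for the exponential of the subharmonic part gives $U\le C$.

Apply the Harnack inequality and the gradient estimate to the positive function $C-u_j$. For $|x|\ge R_0-1$ they give $|\nabla u_j|\le C(1+|u_j|)$, and hence $|\nabla U|\le C$.

**Step 2: points far from the vacua.** Fix a small $\delta>0$. Call $x$ *bad* if $|x|\ge R_0$ and $U(x)$ is at distance at least $\delta$ from every vacuum. A bad point satisfies $\int_{B(x,1)}V\ge c$.

By (15), there are finitely many *centres* $x^0=0,x^1,\dots$ and a fixed $R_1\ge R_0$ such that the discs $B(x^i,R_1)$ cover the bad points. We can arrange that their mutual distances tend to infinity and that $x^i$ is bad for $i\ge1$.

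The complement $\mathcal G$ of these discs is connected and unbounded, so $|U-r^J|<\delta$ on it. In particular,
$$f_j\le-\tfrac12U_j\ \ (j\in I),\qquad V\ge c|\eta|^2,\qquad y=u_I+O(1)\qquad\text{on }\mathcal G .$$
Together with (14), this gives $\int|U_I|\le C$. So $\Delta y$ has bounded total variation.

We claim that $\int_{B(x^i,1)}|U_I|\ge c$ for $i\ge1$. Otherwise, by Step 1, $U_I(x^i+\cdot)\to0$ locally uniformly. Away from the sources,
$$\Delta\sum_{j\in J}(U_j-r_j^J-r^J_j\eta_j)\ge V(U)-C|U_I| .$$
On $\mathcal G$ the sum is $O(|\eta|^2)=O(V)$. Testing with a cutoff at a fixed radius $A>R_1$ gives $\int_{B(x^i,A)}V\le CA^{-2}+o(1)$. For large $A$ this contradicts the badness of $x^i$.

**Step 3: further centres.** We use the standard selection procedure (compare [LWZ]). Let $D(x)=1+\min_i|x-x^i|$.

Suppose $\max D^2|U_I|\to\infty$. Let $x$ be a maximum point and $\rho=|U_I(x)|^{-1/2}$. Then $c\le\rho=o(D(x))$, and $|U_I|\le2\rho^{-2}$ on $B(x,2\rho)\subset\mathcal G$. Since $|\Delta y|\le C\rho^{-2}$ there, the Harnack inequality gives $\int_{B(x,\rho)}|U_I|\ge c$.

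Add $x$ to the centres, update $D$, and repeat. The constant $c$ is the same at every stage. A later centre lies outside $B(x,2\rho)$, because the updated $D^2|U_I|$ is bounded there. So the selected discs are disjoint, and the process stops. We obtain
$$|U_I|\le CD^{-2}. \tag{16}$$
Moreover, for some $c_0>0$, each centre $x^i\ne0$ has a disc of radius $o(|x^i|)$ around it on which $\int|U_I|\ge c_0$.

On $\mathcal G$ we have $\Delta\eta=\mathsf B^2\eta+O(|\eta|^2+|U_I|)$, where $\mathsf B=S_{JJ}\mathsf R$. This matrix is self-adjoint and positive for the inner product defined by $\mathsf R$. So $h=\eta\cdot\mathsf R\eta$ satisfies $\Delta h\ge ch-CD^{-4}$.

Compare $h$ with a multiple of $\sum_i(A^2+|x-x^i|^2)^{-2}$, where $A$ is large and fixed. The maximum principle and interior estimates give
$$|\eta|+|\nabla\eta|\le CD^{-2}\qquad\text{where }D\ge R_1+2. \tag{17}$$

**Step 4: the scale.** Let $Y(x,\rho)$ be the mean of $y$ on $\partial B(x,\rho)$. By (14),
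$$Y(x,\rho)=\text{const}+\frac1{2\pi}\int\log\max(\rho,|x-\xi|)\,\Delta y(d\xi).$$
Hence $Y$ is uniformly Lipschitz in $\log\rho$, and it changes by $O(1)$ when $x$ moves by $O(\rho)$.

Where $D(x)$ is large, (16) gives $y(x)=Y(x,D(x)/2)+O(1)$. On discs of fixed radius about the centres, use $\Delta u_I\ge-C$ and the maximum principle. Altogether,
$$u_I(x)\le Y(x^i,D(x))+C\qquad\text{for all }x, \tag{18}$$
where $x^i$ is a centre nearest to $x$.

Fix a small $\varepsilon\in(0,c_0)$. Let $R\ge R_1$ be the least radius with $\int_{|x|>R}|U_I|\le\varepsilon$. All centres lie in $B_{2R}$. For $\rho\ge R$ we have
$$\rho\,\partial_\rho Y(0,\rho)=-2\beta^k+O(\varepsilon)\le-(2+c)\mathbf 1 .$$
By (16), $Y(0,4R)\le-2\log R+C$. So (18) gives
$$|x|^2|U_I|\le C(R/|x|)^c\qquad\text{for }|x|\ge4R. \tag{19}$$

Put $L=\max(\log R,|Y(0,1)|)$, and suppose first that $L$ is bounded. Then $0$ is the only centre. The bound on $\zeta$ follows from (17) and the maximum principle. The function $z$ has bounded mean on the unit circle, and $\Delta z=O((1+|x|)^{-2-c})$ has integral zero. So $z$ is bounded, and (A) holds.

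From now on assume $L\to\infty$.

**Step 5: the limit tree.** Let $t_{ii'}=\lim L^{-1}\log|x^i-x^{i'}|\in[0,1]$ for $i\ne i'$. These numbers satisfy the ultrametric inequality. Take one half-line $[0,\infty)$ for each centre, and glue the half-lines $i,i'$ along $[t_{ii'},\infty)$. This gives a tree $\mathcal T$. Let $o$ be the endpoint of the half-line of $x^0$.

The uniformly Lipschitz functions
$$\psi^i_k(t)=\frac{Y(x^i,e^{Lt})}{2L}+t\mathbf 1$$
converge locally uniformly. By Step 4 their limits define a continuous function $\psi$ on $\mathcal T$, and $\psi\le0$ by (16).

For $t>0$, put $m_k^i(t)=-\frac1{4\pi}\int_{B(x^i,e^{Lt})}f_I$. On compact subsets of an open edge the circles lie in $\mathcal G$, so $m^i_k$ is nondecreasing there. It converges to a nondecreasing function $m$ at the continuity points of $m$, and
$$\psi'=\mathbf 1-q,\qquad q=Gm-\nu\,1_{\{\text{edge above }o\}} .$$
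By (19), $q=\beta$ at heights greater than $1$.

Map $x\in\mathbb R^2$ to the point $\pi_k(x)$ of height $L^{-1}\log D(x)$ on the half-line of a nearest centre. Suppose $\psi_j<0$ on a compact set $\mathcal C\subset\mathcal T$. Then (18) gives $U_j\le Ce^{-cL}D^{-2}$ on $\pi_k^{-1}(\mathcal C)$, while the integral of $D^{-2}$ over this set is $O(L)$. Thus
$$\int_{\pi_k^{-1}(\mathcal C)}U_j\to0. \tag{20}$$
Consequently, on each edge $dm_j$ is carried by $\{\psi_j=0\}$.

At a branch point $v$, define $m_v$ as the value of $m$ just above $v$ minus the sum of its values just below. Then $m_v\ge0$, because the region between the corresponding circles lies in $\mathcal G$. At a leaf, put $m_v=m(0+)$. In both cases, (20) shows that $m_{v,j}=0$ whenever $\psi_j(v)<0$.

**Step 6: the Pohozaev identity.** Let $W_0=W(U)-W(r^J)$. The stress tensor
$$\Theta_{ab}=\partial_au\cdot S^{-1}\partial_bu-\delta_{ab}\big(\tfrac12\nabla u\cdot S^{-1}\nabla u+W_0\big)$$
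is divergence free off the sources and has trace $-2W_0$. Therefore
$$\oint_{\partial B(x^i,\rho)}\Theta(x-x^i,\mathbf n)+2\int_{B(x^i,\rho)}W_0 \tag{21}$$
vanishes if the disc contains no source. For $i=0$ it is independent of $\rho\ge R_0$. We also have
$$\nabla u\cdot S^{-1}\nabla u=\nabla y\cdot G^{-1}\nabla y+\nabla\eta\cdot S_{JJ}^{-1}\nabla\eta .$$
Where $D$ is large, (16) and (17) give
$$W_0=-\kappa\cdot U_I+O(D^{-4})=\mathbf 1\cdot f_I+O(D^{-4}).$$

Let $t$ be a continuity point of $m$ on an open edge, and let $\rho=e^{Lt}$. For each fixed $A$, the rescaled density $\rho^2U_I(x^i+\rho\xi)$ is bounded on $\{A^{-1}<|\xi|<A\}$ and tends to $0$ in $L^1$ there. Split $\nabla\Gamma*\Delta y$ into the contributions of this annulus, its inside and its outside, and then let $A\to\infty$. We get
$$\rho\nabla y(x^i+\rho\xi)\to-2q\,\xi/|\xi|^2\qquad\text{locally uniformly for }\xi\ne0 .$$
In particular $y$ has bounded oscillation on these annuli, so $\rho^2U_I\to0$ on the circle. The boundary integral in (21) therefore tends to $4\pi\|q\|^2$.

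Now take an outer circle and inner circles of this kind, enclosing either part of an edge or a branch point. Use the centre $x^0$ whenever the disc contains the sources. Subtracting the identities (21) gives
$$4\pi\Big(\|q_{\rm out}\|^2-\sum\|q_{\rm in}\|^2\Big)=8\pi\,\mathbf 1\cdot\Big(m_{\rm out}-\sum m_{\rm in}\Big)=8\pi\Big\langle\mathbf 1,q_{\rm out}-\sum q_{\rm in}\Big\rangle .$$
That is, $P(q_{\rm out})=\sum P(q_{\rm in})$.

Since $\|\psi'\|^2=P(q)+\|\mathbf 1\|^2$, the function $\psi$ is a billiard path on each closed edge. By Lemma 4 it has finitely many break points. Make these vertices, with $m_v$ the jump of $m$, and put the root at height $2$.

It remains to check that $m_v\ge0$ at a leaf. Let $\mathcal A=\{j:\psi_j(v)=0\}$. The vector $m_v$ is supported in $\mathcal A$. For $j\in\mathcal A$ we have $\psi_j'(0+)\le0$, so $(Gm_v)_j\ge1$. Since $G_{\mathcal A\mathcal A}^{-1}$ has nonnegative entries, $m_v\ge0$. We have constructed a balanced tree with exponent $\beta$.

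**Step 7: nontriviality.** Suppose the tree is trivial. Then $\psi_o=0$, so $L=\log R$ for large $k$. Hence $\int_{|x|>R}|U_I|=\varepsilon$.

Also $\psi=(\mathbf 1-\beta)t$ above $o$, and $\psi'=\mathbf 1$ on all other edges. So $\psi<0$ on $\mathcal T\setminus\{o\}$.

If $R\le|x|\le R^2$, then either $D(x)\ge R/2$, or the nearest centre has modulus at least $R/2$. So $\pi_k$ maps this annulus into a fixed compact subset of $\mathcal T\setminus\{o\}$. Now (19) and (20) give $\int_{|x|>R}|U_I|\to0$, a contradiction. Thus (B) holds. ∎

## 6. The radial degree

In this section $G$ is any $d\times d$ Stieltjes matrix and $\nu\ge0$. We study radial non-topological solutions of (4) with $S=G$ and $\mu=\nu\delta_0$.

For $s\in\mathbb R^d$, let $u_s$ be the local radial solution with $u_s=2\nu\log|x|+s+o(1)$ at $0$. Put
$$\tau=\log|x|,\qquad \varphi=\tfrac12u_s+\tau\mathbf 1,\qquad Z_j=e^{2\varphi_j},\qquad p_0=\mathbf 1+\nu .$$
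Then $\varphi'(-\infty)=p_0$, and
$$(G^{-1}\varphi'')_j=-\tfrac12Z_j\big(1-e^{-2\tau}(GZ)_j\big), \tag{22}$$
$$\Big(\|\varphi'\|^2+\tfrac12\mathbf 1\cdot Z-\tfrac14e^{-2\tau}Z\cdot GZ\Big)'=\tfrac12e^{-2\tau}Z\cdot GZ. \tag{23}$$
A continuity argument in (22) gives the following stability property.

**(S)** If $\tau_1\ge0$, $\varphi'(\tau_1)\le-c\mathbf 1$ and $|Z(\tau_1)|$ is small in terms of $c$, then the solution is global. For $\tau\ge\tau_1$ it satisfies
$$|Z(\tau)|\le|Z(\tau_1)|e^{-c(\tau-\tau_1)},\qquad |\varphi'(\tau)-\varphi'(\tau_1)|\le C_c|Z(\tau_1)| .$$

Let $\mathcal D$ be the set of $s$ for which $u_s$ has type $(\emptyset,b(s))$ for some $b(s)\in(1,\infty)^d$. By (S), $\mathcal D$ is open and $b$ is continuous. Integrating (23) gives, as in [HL] for rank two,
$$\|b(s)-\mathbf 1\|>\|p_0\|. \tag{24}$$

Call $\beta\in(1,\infty)^d$ *proper* if some closed ball around it has compact preimage under $b$. Proper points form an open set, on which the Brouwer degree $\deg(\beta)$ of $b$ is defined and locally constant. Set
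$$\mathcal O=\{\beta\text{ proper}:\deg(\beta)\ne0\}.$$

**Lemma 7.** *Suppose $b(s^k)\to\beta\in(1,\infty)^d$ and no subsequence of $s^k$ converges in $\mathcal D$. Then, along a subsequence, $Z_k$ and $\varphi_k'$ are bounded, and there are $L_k\to\infty$ such that $\varphi_k(L_kt)/L_k$ converges to a billiard path $\psi$ on $[0,\infty)$. It satisfies*
$$\psi(0)\ne0,\qquad \psi'(0+)=p_0-Gm,\qquad m\ge0,\qquad m\cdot\psi(0)=0 .$$
*For large $t$ we have $\psi(t)=a+(\mathbf 1-\beta)t$, where $a$ is the offset of a balanced tree with exponent $\beta$, and $\langle a,\mathbf 1-\beta\rangle<0$.*

*Proof.* Alternative (A) would give convergence in $\mathcal D$, so $L\to\infty$ in the proof of Proposition 6. The only centre is $0$. Otherwise, rotating the disc of mass $c_0$ from Step 3 would contradict $\int|U|\le C$. So the tree is a path, and $\psi$ is a billiard path.

If $\psi(0)=0$, the proof of Lemma 4 shows that $\psi$ is linear, so the tree is trivial. Hence $\psi(0)\neq0$. Comparing linear coefficients of the polynomial $\|\psi\|^2$ gives $\langle a,\mathbf 1-\beta\rangle=\langle\psi(0),p_0\rangle<0$. ∎

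### Wall-crossing

Delete the last component, and mark the objects of the resulting subsystem with a hat: $\hat G,\hat\nu,\hat{\mathcal D},\hat b,\hat{\mathcal O}$. If $d=1$, the subsystem is a point and has degree $1$. For $\hat\beta\in(1,\infty)^{d-1}$ put
$$p(\hat\beta)=p_0-G\big(\hat G^{-1}(\hat\beta+\hat\nu),\,0\big).$$
Its first $d-1$ components are $\mathbf 1-\hat\beta$. These vectors fill an open subset of the affine hyperplane $\langle p,e_d\rangle=\langle p_0,e_d\rangle$, which does not contain $0$.

Start an ordinary billiard trajectory in the negative orthant at $-e_d$, with velocity $p(\hat\beta)$. Call $\hat\beta$ *regular* if for $t>0$ the trajectory meets only interiors of facets, does so finitely often, and has final velocity $<0$.

Almost every $\hat\beta$ is regular. Indeed, by Sinai's theorem [Si], a billiard trajectory in a polyhedral cone has a bounded number of reflections. By unfolding, hitting a face of codimension two confines $p(\hat\beta)$ to countably many proper linear subspaces. So does ending with a zero velocity component.

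The final part of a regular trajectory is $w(-e_d+tp(\hat\beta))$, where $w$ is a product of reflections. Regularity is an open condition, and $w$ is locally constant.

Let $O\subset\hat{\mathcal O}$ be a small ball of regular points with the same $w$. Put
$$\Xi(\hat\beta)=\mathbf 1-wp(\hat\beta),\qquad a_0=-we_d .$$
The map $\Xi$ is an affine isomorphism from $O$ onto an open piece of a hyperplane $\mathcal H$ with normal $a_0$.

**Lemma 8.** *For almost every $\hat\beta_0\in O$ and all small $\varepsilon>0$, the points $\Xi(\hat\beta_0)\pm\varepsilon a_0$ are proper. Their degrees differ by $\pm\widehat{\deg}(\hat\beta_0)$.*

*Proof.* Write $s=(\hat s,s_d)$.

*Claim 1. If $\hat s^k\to\hat s\in\hat b^{-1}(O)$ and $s^k_d=-2L_k\to-\infty$, then $s^k\in\mathcal D$ for large $k$, and $b(s^k)\to\Xi(\hat b(\hat s))$.*

Let $p=p(\hat b(\hat s))$. By continuous dependence on $\hat s$ and $e^{s_d}$, we can choose $\tau_k\to\infty$ with $\tau_k=o(L_k)$ such that
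$$\varphi_k(\tau_k)/L_k\to-e_d,\qquad\varphi_k'(\tau_k)\to p,\qquad Z_k(\tau_k)\to0 .$$
By (23) and a continuity argument, the solution is global, and
$$\|\varphi_k'\|^2+\tfrac12\mathbf 1\cdot Z_k=\|p\|^2+o(1)\qquad\text{for }\tau\ge\tau_k .$$
Then (22) gives $\int_{\tau_k}^\infty|Z_k|\le C$. Hence every limit of $\varphi_k(L_kt)/L_k$ is a billiard path starting at $-e_d$.

For a small fixed $t_0$, we have $Z_{k,d}\le e^{-L_k}$ on $[\tau_k,t_0L_k]$. The other components decay there as in (S). So the initial velocity of the limit is $p$, and the limit is the regular trajectory. Applying (S) after its last reflection proves the claim.

Now choose $\beta_0=\Xi(\hat\beta_0)$ so that the conclusion of Lemma 5(ii) holds at $\beta_0$ for $\mathcal H$.

*Claim 2. Suppose $b(s^k)\to\beta_0$ and no subsequence converges in $\mathcal D$. Then, along a subsequence, $s_d^k\to-\infty$ and $\hat s^k$ converges to a point of $\hat b^{-1}(\hat\beta_0)$.*

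The offset $a$ in Lemma 7 is a multiple of $a_0$. Both $\langle a,\mathbf 1-\beta_0\rangle$ and $\langle a_0,\mathbf 1-\beta_0\rangle=-\langle e_d,p_0\rangle$ are negative. After rescaling $L_k$, we may therefore assume $a=a_0$.

By backward uniqueness, $\psi$ is the regular trajectory of $\hat\beta_0$. So $\psi(t)=-e_d+tp(\hat\beta_0)$ for small $t$, and $s^k_d\to-\infty$.

For small $t_0$, the first $d-1$ components of $\varphi_k$ solve the subsystem on $\tau\le t_0L_k$ up to an error $O(e^{-L_k})$. Compare them with the exact solution of the subsystem with initial value $\hat s^k$. On the unit disc $U$ is bounded, and for $\tau\ge0$ the function $Z$ is bounded. So Gronwall's inequality bounds the difference, and its derivative, by $Ce^{-L_k+Ct_0L_k}$. This tends to $0$ if $t_0$ is small.

By (S) at $\tau=t_0L_k$, we get $\hat s^k\in\hat{\mathcal D}$ and $\hat b(\hat s^k)\to\hat\beta_0$. Since $\hat\beta_0$ is proper, the claim follows.

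*The jump.* Choose a bounded open neighbourhood $\mathcal N$ of $\hat b^{-1}(\hat\beta_0)$ whose closure lies in $\hat b^{-1}(O)$. By Claim 1, $\overline{\mathcal N}\times(-\infty,-\ell_0]\subset\mathcal D$ for some $\ell_0$. Moreover, $b(\cdot,-\ell)\to\Xi\circ\hat b$ uniformly on $\overline{\mathcal N}$ as $\ell\to\infty$.

By Claim 2, there is a closed ball $\mathcal U$ around $\beta_0$ such that
$$b^{-1}(\mathcal U)\setminus\big(\mathcal N\times(-\infty,-\ell_0)\big)$$
is compact. So the interior points of $\mathcal U$ that are not in $\mathcal H$ are proper.

For large $\ell$, restrict $b$ to the manifold with boundary $\mathcal D\cap\{s_d\ge-\ell\}$. The restriction is proper over $\mathcal U$, and all preimages of $\beta_0\pm\varepsilon a_0$ lie in the interior of this manifold. The difference of the two degrees is therefore the intersection number of the image of the boundary with the segment joining the two points.

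Up to sign, this number is $\deg(\operatorname{pr}_{\mathcal H}b(\cdot,-\ell),\mathcal N,\beta_0)$. For large $\ell$ it equals $\deg(\Xi\circ\hat b,\mathcal N,\beta_0)=\pm\widehat{\deg}(\hat\beta_0)$. ∎

**Proposition 9.** *The open set $\mathcal O$ is unbounded. If $d=1$, it equals $(\nu+2,\infty)$.*

*Proof.* Let $d=1$. In Lemma 7 we then have $m=0$, so the only point that can fail to be proper is $\nu+2$. The degree is $0$ below this value by (24). It is $\pm1$ above it by Lemma 8.

For $d>1$, use induction and apply Lemma 8 with $\hat\beta_0$ arbitrarily large. At least one of the two points it provides lies in $\mathcal O$. Finally, $\|\Xi(\hat\beta_0)-\mathbf 1\|=\|p(\hat\beta_0)\|$ tends to infinity with $\hat\beta_0$. ∎

**Proposition 10.** *Let $G$ be the Gram matrix of a system of simple roots, possibly reducible. Identify these roots with $\alpha_j=Ge_j$. Put $\xi=\beta-\mathbf 1$ and $\xi^*=-w_0p_0$. Then $\beta$ is proper, with degree $\pm1$, whenever*
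$$0<\langle\xi-\xi^*,e_j\rangle<2\xi_j/G_{jj}\qquad\text{for all }j. \tag{25}$$

*Proof.* Let $\mathcal W$ be the Weyl group. Without the term containing $e^{-2\tau}$, (22) is the open Toda lattice. For each $\mathcal W$-invariant polynomial $h$, the Toda lattice has a polynomial first integral $\tilde h(\varphi',Z)$ with $\tilde h(\cdot,0)=h$; see [Ko].

In Lemma 7, the derivative of $\tilde h(\varphi_k',Z_k)$ is $O(e^{-2\tau})$, and $Z_k(L_kt)\to0$ for almost every $t$. So $\psi'$ stays in one $\mathcal W$-orbit.

Since $\psi(0)\neq0$, some $m_j$ vanishes. For this $j$ we have $\langle\psi'(0+),e_j\rangle=\langle p_0,e_j\rangle$. As $-w_0$ permutes the vectors $e_j$, every point that is not proper lies on a wall
$$\langle\xi,we_j\rangle=\langle\xi^*,e_j\rangle,\qquad w\in\mathcal W,\quad1\le j\le d .$$

The vector $\frac12G_{jj}e_j$ is a fundamental weight. Every other weight in its orbit lies below $\frac12G_{jj}e_j-\alpha_j$ in the root order. So for $\xi>0$ and $we_j\ne e_j$,
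$$\langle\xi,we_j\rangle\le\langle\xi,e_j\rangle-2\xi_j/G_{jj}.$$
Thus the convex set (25) meets no wall, and the degree is constant on it.

Near $\xi^*$, write $\xi=\xi^*+Gc$. The only walls there are $c_j=0$, and (25) becomes $c>0$. Also $\|\xi\|^2=\|p_0\|^2+2\xi^*\cdot c+O(|c|^2)$. So every other open orthant contains points arbitrarily near $\xi^*$ that violate (24). Near $\xi^*$, the degree on those orthants is $0$.

By induction on $d$, we may apply Lemma 8 with $\widehat{\deg}=\pm1$ and $\hat\beta_0-\mathbf 1$ arbitrarily close to $\hat\xi^*$. Then $p(\hat\beta_0)$ is close to $\hat w_0p_0$, where $\hat w_0$ is the longest element for the subsystem. The final velocity lies in $\mathcal Wp(\hat\beta_0)$ and is negative, so it is close to $w_0p_0=-\xi^*$.

Hence there are proper points arbitrarily near $\xi^*$ whose degrees differ by $\pm1$. The degree on (25) must be $\pm1$. ∎

## 7. Proof of Theorem 1

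We use a classical fact about circle actions (compare [IMV]).

**Lemma 11.** *Let $S^1$ act strongly continuously by linear isometries on a Banach space. Let $T$ be an equivariant compact map with no fixed point on the boundary of a ball centred at $0$. Then $\mathrm{id}-T$ has the same degree on this ball as its restriction to the fixed subspace.*

*Proof.* Vectors lying in finite-dimensional invariant subspaces are dense. So Schauder approximation and averaging reduce the statement to an equivariant map $(F_0,F_1)$ on a finite-dimensional space $E_0\oplus E_1$, where $E_0$ is the fixed subspace.

Using an invariant cutoff, replace $F_1(x_0,x_1)$ by $x_1$ near the zeros in $E_0$. These zeros then contribute the degree of the restriction. The other zeros form a compact invariant set on which $\mathbb Z/p$ acts freely for every large prime $p$. Their contribution is divisible by all such $p$, so it vanishes. ∎

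Take $G,\nu$ from (9), $\Sigma$ from Section 4 and $\mathcal O$ from Section 6. Fix $\beta\in\mathcal O\setminus\Sigma$.

**The homotopy.** For $0\le\theta\le1$, put
$$S^\theta=\begin{pmatrix}S_{JJ}&\theta S_{JI}\\ \theta S_{IJ}&G+\theta^2S_{IJ}S_{JJ}^{-1}S_{JI}\end{pmatrix}.$$
Let $\tilde\mu$ be the image of $\mu$ under $x\mapsto\theta x$, and put
$$\mu_J^\theta=\theta\tilde\mu_J,\qquad \mu^\theta_I=\tilde\mu_I+(1-\theta^2)Qn_J\,\delta_0 .$$
Each $S^\theta$ is a Stieltjes matrix, and $G$ and $\nu$ do not depend on $\theta$. At $\theta=1$ we have the given problem. At $\theta=0$ it splits into the $S_{JJ}$-system without vortices and the $G$-system with source $\nu\delta_0$.

**The operator.** Let $X_1$ be the space of continuous $\zeta:\mathbb R^2\to\mathbb R^J$ with $(1+|x|)\zeta\to0$, with the weighted supremum norm. Let $X_0$ be the space of continuous $z:\mathbb R^2\to\mathbb R^I$ that have a limit at infinity, with the supremum norm.

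Given $(\zeta,z)\in X_1\times X_0$, recover $u$ from (13), using the data at $\theta$. Define
$$F=Gf_I+g_I+Qg_J+\beta\Delta\omega,$$
$$T_1=(\mathsf B^2-\Delta)^{-1}\big[\mathsf B^2\zeta-(Sf)_J-g_J\big],$$
$$T_0=z(\infty)+\int F+\Gamma*\Big(F-\frac{\Delta\omega}{4\pi}\int F\Big).$$
On bounded sets, the bracket in $T_1$ is $O((1+|x|)^{-2})$, because the terms linear in $\zeta$ cancel. Also $F=O((1+|x|)^{-2-c})$. The kernel of $(\mathsf B^2-\Delta)^{-1}$ decays exponentially. The factors $e^{u^0}$ are bounded and depend continuously on $\theta$ in $L^p_{\rm loc}$.

It follows that $T=(T_1,T_0)$ is a compact homotopy. At a fixed point, evaluation at infinity gives $\int F=0$. So the fixed points are exactly the solutions of type $(J,\beta)$.

Since $\beta\notin\Sigma$ and $G^{-1}\nu>0$, Lemma 5(i) excludes alternative (B) of Proposition 6. The fixed points are therefore bounded uniformly in $\theta$. The degree of $\mathrm{id}-T$ on a large ball is independent of $\theta$.

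**The degree at $\theta=0$.** Here $T$ is a product map. By the energy identity (15) for the $S_{JJ}$-system, the only fixed point of $T_1$ is $0$. Its index is $1$, because $T_1$ has zero derivative there. By Lemma 11, we may restrict $T_0$ to radial functions.

For $s\in\mathcal D$, put
$$z_s=u_s-u^0+b(s)\omega,\qquad F_s=\Delta(u_s-u^0+\beta\omega).$$
By (S), these depend continuously on $s$, and $F_s$ decays locally uniformly in $s$. The radial fixed points are the functions $z_s$ with $b(s)=\beta$. By excision, we may restrict to those $z$ for which $s=z(0)$ lies in a relatively compact neighbourhood of $b^{-1}(\beta)$ in $\mathcal D$.

Replace $F$ in $T_0$ by $\sigma F+(1-\sigma)F_{z(0)}$, for $0\le\sigma\le1$. A fixed point then solves
$$\Delta u=\sigma Gf(e^u)+(1-\sigma)Gf(e^{u_s})+4\pi\nu\delta_0$$
with initial value $s$. Uniqueness for the radial initial value problem gives $u=u_s$. So the fixed points do not change with $\sigma$.

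At $\sigma=0$ we have
$$z-T_0z=\big(z-z(\infty)\big)-\big(z_s-z_s(\infty)\big)+4\pi\big(b(s)-\beta\big),\qquad s=z(0).$$
In the coordinates $(z-z(\infty),s)$, this map is homotopic to the product of the identity and $s\mapsto b(s)-\beta$. Its degree is $\deg(\beta)\neq0$. Hence a solution exists at $\theta=1$.

Proposition 9 shows that $\mathcal O$ is unbounded. Together with the countability of $\Sigma$ for $d=1$, it proves (b).

If $J=\emptyset$, then $G=S$, $\nu=n$ and $G^{-1}=\Lambda(K^T)^{-1}$. So (25) is exactly (3), and Proposition 10 proves (a). ∎
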